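# The Petrovskiĭ criterion for p-parabolic equations, for every p ≠ 2

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give an explicit necessary and sufficient condition for regularity of the vertex of $\{|x|<\zeta(t)\}$, for every profile $\zeta$, every dimension and every $p\ne2$. It also holds for nonsymmetric domains with thick complement and for equations with measurable coefficients. For arbitrary shrinking domains we prove a Wiener-type criterion in the whole range $1<p<2$. We also show that one barrier does not imply regularity for any $p>2$, in any dimension.

## 1. Introduction

Let $\Theta\subset\mathbb R^{n+1}$ be bounded and open, with $(0,0)\in\partial\Theta$. We study the Perron regularity of the origin for
$$u_t=\Delta_pu,\qquad 1<p<\infty. \tag{1}$$
The model case, studied by Petrovskiĭ [P] for $p=2$, is
$$\Theta_\zeta=\{(x,t):|x|<\zeta(t),\ -1<t<0\}.$$

### Known results

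Björn, Björn and Gianazza [BBG, Theorem 1.1], improving [Lq] and [BBGP], treated $\zeta=K|t|^q$. The origin is regular if $q>1/p$ and irregular if $q<1/p$. At $q=1/p$ they proved irregularity for $p>2$ and left $p<2$ open. For $p>2$ they also proved regularity if $\zeta(t)|t|^{-1/p}\to0$, and irregularity if the lower limit is positive.

Avelin and Parviainen [AP1] recently proved Wiener criteria for (1) in arbitrary open sets, assuming
$$n\ge2,\qquad p>\frac{2n}{n+1},\qquad p\ne2. \tag{2}$$
In the singular part of this range they deduced a Petrovskiĭ-type criterion, which gives regularity at $q=1/p$.

A *traditional barrier* is a positive $p$-superparabolic function that tends to zero at the origin and has positive lower limit at all other boundary points. That one can exist at an irregular point was proved in [BBG] for $p<2$ and conjectured there for $p>2$. The conjecture was proved for $2<p<n$ in [AP2].

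### New results

Our first two theorems concern the more general equation
$$u_t=\operatorname{div}A(x,t,\nabla u). \tag{3}$$
Here $A$ is measurable in $(x,t)$ and continuous in $\xi$, and for some $c_0,c_1>0$
$$A(x,t,\xi)\cdot\xi\ge c_0|\xi|^p,\quad |A(x,t,\xi)|\le c_1|\xi|^{p-1},\quad (A(x,t,\xi)-A(x,t,\xi'))\cdot(\xi-\xi')\ge0 .$$
From now on $n\ge1$, $p\ne2$ and $m=1/(2-p)$.

**Theorem 1.** *Let $\zeta$ be positive, bounded and lower semicontinuous on $(-1,0)$, and put $\zeta_*(t)=\min_{[-1/2,t]}\zeta$. The origin is regular for (3) in $\Theta_\zeta$ if and only if*
$$\int_{-1/2}^0\Big(\frac{|t|}{\zeta_*(t)^p}\Big)^{1/(2-p)}\frac{dt}{|t|}=\infty\qquad\text{when }1<p<2,$$
$$\liminf_{t\uparrow0}\frac{\zeta(t)}{|t|^{1/p}}=0\qquad\text{when }p>2 .$$

So for all $1<p<2$ and all $n$, the profile $K|t|^q$ is regular exactly when $q\ge1/p$. This completes [BBG, Theorem 1.1]. More precisely, a profile equal to $K|t|^{1/p}\,|\log|t||^\beta$ near $0$ is regular exactly when $\beta\le(2-p)/p$. Unlike for $p=2$, the answer does not depend on the coefficients.

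For a general $\Theta$, put $E=\mathbb R^{n+1}\setminus\Theta$, $E_t=\{x:(x,t)\in E\}$ and $d(t)=\operatorname{dist}(0,E_t)$. Let
$$I_j=[-2^{-j},-2^{-j-1}],\qquad d_j=\inf_{I_j}d,\qquad b_j=2^{-j}/d_j^p\in(0,\infty].$$
Consider two conditions.

* **(P)** $\sum_j\min\{1,b_j\}^m=\infty$ if $p<2$, and $\limsup_jb_j=\infty$ if $p>2$.
* **(D)** There are $\kappa,r_*>0$ such that $|E_t\cap B_r|\ge\kappa|B_r|$ whenever $-r_*\le t<0$ and $2d(t)\le r\le r_*$.

**Theorem 2.** *For every $\Theta$, regularity of the origin for (3) implies (P). If (D) holds, then regularity is equivalent to (P).*

Condition (D) requires no regularity in time. It holds if the time sections of $\Theta$ are convex, or satisfy a uniform exterior cone or measure density condition.

Next we drop (D). Call $\Theta$ *shrinking* if $E_t\subset E_{t'}$ for all $t<t'<0$ close to $0$. Put $Q_R=B_R\times(-R^p,R^p)$, and for $0<r<R$ put
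$$K(R,r)=E\cap\big(\overline B_R\times[-R^p,-r^p]\big).$$
A *competitor* at height $h$ is a continuous weak supersolution $U\ge0$ in $Q_{2R}$ with $U\ge h$ on $K(R,r)$. Let $P_h(R,r)$ be the infimum of $U(0,0)$ over all competitors.

**Theorem 3.** *Let $1<p<2$ and $R_k=e^{-2^k}$. If $\Theta$ is shrinking, the origin is regular for (1) if and only if*
$$\sum_kP_h(R_k,R_{k+2})=\infty\quad\text{for every }h>0 .$$
*The condition is sufficient for arbitrary $\Theta$.*

**Theorem 4.** *For every $p>2$ and $n\ge1$, there is a bounded domain in which the origin has a traditional barrier but is irregular for (1).*

For (1) in the range (2), regularity is already characterized by [AP1], and we claim no priority for Theorems 1–3 there. The new cases are $1<p\le2n/(n+1)$, dimension one, and, in Theorems 1 and 2, general $A$ for every $p\ne2$. Theorem 4 is new for $p\ge n$.

Section 7 shows that the capacity criterion of [AP1] does not extend to $p<2n/(n+1)$. We do not prove necessity in Theorem 3 for sets that are not shrinking.

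Adding increments along a selected chain of nested cylinders is also the sufficiency scheme of [AP1], and series of potentials go back to Landis. Lemma 5 is an estimate of a classical type; compare [DH]. The main tool for Theorem 3 is Lemma 9, a pointwise estimate for differences that holds for all $1<p<2$.

## 2. Preliminaries

Solutions, subsolutions and supersolutions are weak and continuous. The class of equations (3), with fixed $c_0,c_1$, is invariant under translations and under $(x,t)\mapsto(ax,a^pt)$. It is also invariant under $u\mapsto-u$, which replaces $A$ by $A^*(x,t,\xi)=-A(x,t,-\xi)$.

For (1), a *superfunction* means a $p$-superparabolic function, as in [BBGP]. These include all supersolutions. For general (3), it means a supersolution. The proofs of Theorems 1 and 2 work with either convention. *Subfunctions* are defined symmetrically.

For $f\in C(\partial\Theta)$, let $\mathcal L_f$ be the class of subfunctions $v$ in $\Theta$, bounded above, with $\limsup v\le f$ on $\partial\Theta$. The lower Perron solution is $\underline Hf=\sup\mathcal L_f$, and $\overline Hf$ is defined symmetrically. The origin is *regular* if both tend to $f(0,0)$ there, for every $f$.

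We use the following standard facts.

**(F1) Comparison.** Let $u$ be a superfunction and $v$ a subfunction in a bounded open set $G$. Suppose $\infty\ne\limsup v\le\liminf u\ne-\infty$ at each point of $\partial G\cap\{t<T\}$. Then $v\le u$ in $G\cap\{t<T\}$. For (1) this is [BBGP, Theorem 2.4]. For continuous sub- and supersolutions it follows by testing with $(v-u-\varepsilon)_+$. In particular $\underline Hf\le\overline Hf$.

**(F2) Existence and regularity.**

* Consider a cylinder over a ball, with Lipschitz initial values and matching constant lateral values. Then (3) has a solution continuous on the closed cylinder. The same holds with an added source $c(x,t)(h-u)$, where $0\le c\in L^\infty$. See [L, Ch. 2] and [D, Chs. III–IV].
* Solutions bounded by $h$ are locally Hölder continuous, with constants depending only on $h$, the structure and the geometry [D, Chs. III–IV]. Locally uniform limits of solutions are solutions, by Caccioppoli's inequality and Minty's argument.
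* The positive part of a subsolution is a subsolution. Uniformly bounded nonnegative subsolutions that tend to zero in measure do so locally uniformly, by De Giorgi's lemma [DGV, Ch. 3].

**(F3) Expansion of positivity** [DGV, Ch. 4, Propositions 4.1 and 5.1]. For every $\kappa\in(0,1]$ there are $\theta>0$, $\eta,\sigma\in(0,1)$ and $L>1$, depending only on $n,p,c_0,c_1,\kappa$, with the following property. Let $M,\rho>0$ and $s=\theta M^{2-p}\rho^p$. Let $U\ge0$ be a supersolution in $B_{L\rho}\times(t',0]$, where $t'<-s$. Then
$$|\{U(\cdot,-s)\ge M\}\cap B_\rho|\ge\kappa|B_\rho|\quad\Longrightarrow\quad U\ge\eta M\ \text{ on }B_\rho\times[-\sigma s,0].$$
This holds for all $1<p<2$ and all $p>2$.

**(F4) Embedding and iteration** [D, Ch. I]. If $w$ has zero lateral values, then
$$\iint|w|^{p(n+2)/n}\le C\Big(\iint|\nabla w|^p\Big)\Big(\sup_t\int w^2\Big)^{p/n}.$$
If $0\le Y_{i+1}\le Kb^iY_i^{1+a}$, with $a>0$ and $b>1$, and if $Y_0\le K^{-1/a}b^{-1/a^2}$, then $Y_i\to0$.

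## 3. Necessity of (P)

**Lemma 5.** *Let $h>0$, $l\ge0$ and $0<t_1-t_0\le s$. Let $v\le h$ be a subfunction in an open set containing $\overline B_r(y)\times[t_0,t_1)$, with $v\le l$ on $\overline B_r(y)\times\{t_0\}$. Then on $\overline B_{r/4}(y)\times[t_0,t_1)$,*

* *$v\le l+C_0(s/r^p)^m$ if $p<2$;*
* *$v\le l$ if $p>2$ and $C_0h^{p-2}s\le r^p$.*

*Here $C_0=C_0(n,p,c_0,c_1)$.*

*Proof.* We may assume $y=0$, $t_0=0$ and $r=2$. Let $W$ be the solution in $B_2\times(0,s)$ with parabolic boundary values $h(|x|-1)_+$. By (F1), $0\le W\le h$, and $v\le l+W$ for $t<t_1$.

Put $S(\varrho)=\sup_{B_\varrho\times(0,s)}W$. We claim that
$$S(\varrho)^2\le C\delta^{-n-p}\,s\,S(\varrho+\delta)^p\qquad\text{for }\tfrac12\le\varrho<\varrho+\delta\le1. \tag{4}$$
For $k>0$ let
$$k_i=k(1-2^{-i}),\quad \varrho_i=\varrho+2^{-i}\delta,\quad w_i=(W-k_i)_+,\quad Y_i=\int_0^s\!\!\int_{B_{\varrho_i}}w_i^p .$$
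Let $B'$ be the ball of radius $(\varrho_i+\varrho_{i+1})/2$. Test with $w_i\phi^p$, where $\phi$ is a time-independent cutoff in $B_{\varrho_i}$ equal to $1$ on $B'$. Since $w_i(\cdot,0)=0$ in $B_1$,
$$\sup_t\int_{B'}w_i^2+\int_0^s\!\!\int_{B'}|\nabla w_i|^p\le C2^{ip}\delta^{-p}Y_i .$$
Apply (F4) to $w_i$ times a cutoff in $B'$ equal to $1$ on $B_{\varrho_{i+1}}$. As $w_i\ge2^{-i-1}k$ where $w_{i+1}>0$, we obtain
$$Y_{i+1}\le Cb^i\,(k^{-2}\delta^{-n-p})^{p/n}\,Y_i^{1+p/n}.$$
Hence $S(\varrho)\le k$ if $Y_0\le ck^2\delta^{n+p}$. Since $Y_0\le CsS(\varrho+\delta)^p$, this proves (4).

If $p<2$, the numbers $S_i=S(1-2^{-i-1})\le h$ satisfy $S_i\le Cb^is^{1/2}S_{i+1}^{p/2}$. Iterating, and using $\frac12\sum_{i\ge0}(p/2)^i=m$, gives $S(1/2)\le Cs^m$.

If $p>2$, the numbers $Z_i=s^{1/(p-2)}S(\frac12+2^{-i-1})$ satisfy $Z_{i+1}\le Cb^iZ_i^{p/2}$. By (F4), $S(1/2)=0$ when $sh^{p-2}$ is small. ∎

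**Proof of necessity in Theorem 2.** Suppose (P) fails. Choose $J$ such that $\sum_{j\ge J}b_j^m<\infty$ if $p<2$, and $\sup_{j\ge J}b_j<\infty$ if $p>2$. Put
$$\tau(r)=\sup\{2^{-j}:j\ge J,\ d_j\le r\},\qquad\sup\emptyset=0 .$$
Then $\tau$ is nondecreasing, and $\overline B_r\times[-2^{-J},-\tau(r))\subset\Theta$.

Let $r_k=4^{-k}$. If $p>2$, then $\tau(r)\le Cr^p$. If $p<2$, then
$$\sum_k\Big(\frac{\tau(r_k)}{r_k^p}\Big)^m\le\sum_{j\ge J}2^{-jm}\sum_{k:\,r_k\ge d_j}r_k^{-pm}\le C\sum_{j\ge J}b_j^m<\infty .$$
The numbers $s_k=\tau(r_{k-1})+r_k^{2p}$ decrease strictly to $0$. Choose $k_0$ with $s_{k_0}<2^{-J}$, and define $h$ and $\varepsilon_k$ as follows.

* If $p<2$, let $h=1$ and $\varepsilon_k=C_0(s_k/r_k^p)^m$. Increase $k_0$ so that $\sum_{k\ge k_0}\varepsilon_k\le1/2$.
* If $p>2$, let $\varepsilon_k=0$. Take $h>0$ so small that $C_0h^{p-2}s_k\le r_k^p$ for all $k\ge k_0$.

Let $f=h\min\{1,(1+2t/s_{k_0})_+\}$ and $v\in\mathcal L_f$. By (F1), $v\le h$ in $\Theta$, and $v\le0$ for $t<-s_{k_0}/2$.

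Suppose $k\ge k_0$ and $v\le l$ on $\overline B_{r_k}\times\{-s_k\}$, with $l\ge0$. Since $-s_k<-s_{k+1}<-\tau(r_k)$, Lemma 5 gives $v\le l+\varepsilon_k$ on $\overline B_{r_{k+1}}\times\{-s_{k+1}\}$.

By induction, $\underline Hf(0,-s_k)\le h/2$ for all $k\ge k_0$. Since $f(0,0)=h$, the origin is irregular. ∎

## 4. Potentials and sufficiency of (P)

Fix $h,R,r$. Write $K=K(R,r)$, and let $K_\delta$ be its closed $\delta$-neighbourhood. The *potential* $u$ of $K$ is the pointwise infimum of all competitors. Thus $u(0,0)=P_h(R,r)\le h$.

**Lemma 6.** *For each small $\delta>0$ there is a supersolution $u_\delta$ in $Q_{2R}$ such that*

* *$0\le u_\delta\le h$, and $u_\delta$ vanishes continuously on the parabolic boundary;*
* *$u_\delta$ is a solution off $K_\delta$, and $u\le u_\delta+\delta$.*

*The potential $u$ is a solution off $K$. For (1), if $\Theta$ is shrinking and $R$ is small, then $u_\delta$ is nondecreasing in $t$ for $t\le-r^p$.*

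*Proof.* Solve
$$w_t-\operatorname{div}A(x,t,\nabla w)=\Lambda\mathbf 1_{K_\delta}(h-w) \tag{5}$$
in $Q_{2R}$ with zero parabolic boundary values. Then $0\le w\le h$.

In the interior of $K_\delta$, the function $h-w$ is a subsolution for $A^*$. Testing with $(h-w)\phi^p$, where $\phi$ is supported there, gives $\Lambda\iint(h-w)^2\phi^p\le C(h,\phi)$. By (F2), $w\to h$ uniformly on $K$ as $\Lambda\to\infty$.

Take $u_\delta=w$, with $\Lambda$ so large that $w\ge h-\delta$ on $K$. Then $u_\delta+\delta$ is a competitor, so $u\le u_\delta+\delta$.

Let $U$ be any competitor and $\varepsilon>0$. For small $\delta$ we have $U+\varepsilon>h$ on $K_\delta$. By (F1) in $Q_{2R}\setminus K_\delta$, it follows that $u_\delta\le U+\varepsilon$. Hence $u_\delta\to u$ pointwise. By (F2), the convergence is locally uniform off $K$, and $u$ is a solution there.

In the shrinking case, $\operatorname{dist}((x,t),K)$ is nonincreasing in $t$ for $t\le-r^p$. So for $a>0$, the function $w(x,t+a)$ is a nonnegative supersolution of (5) for $t\le-r^p-a$. It dominates $w$ by weak comparison. ∎

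**Lemma 7.** *Suppose $\sup_{r<R}P_h(R,r)=h$ for all $h,R>0$, for both $A$ and $A^*$. Then the origin is regular.*

*Proof.* We may assume $f(0,0)=0$. Let $h>\max|f|$ and $\gamma>0$. Choose $R$ with $|f|\le\gamma$ on $\partial\Theta\cap Q_{2R}$. Then choose $r$ such that the potential satisfies $u(0,0)\ge h-\gamma$.

The function $(u-\gamma-ht_+/R^p)_+$ has compact support in $Q_{2R}$. Extend it by zero. Then
$$v=(u-\gamma-ht_+/R^p)_+-h-\gamma$$
is a subsolution in $\Theta$. It is at most $-\gamma$ everywhere and equals $-h-\gamma$ off that support. Hence $v\in\mathcal L_f$.

Since $v$ is continuous at the origin, $\liminf\underline Hf\ge v(0,0)\ge-3\gamma$ there. By reflection, $\limsup\overline Hf\le3\gamma$. Now use $\underline Hf\le\overline Hf$ and let $\gamma\to0$. ∎

Assume (D), and take $\theta,\eta,\sigma,L$ from (F3). Call $(s,\rho)$ *admissible* if $|E_{-s}\cap B_\rho|\ge\kappa|B_\rho|$. Put $M(s,\rho)=\big(s/(\theta\rho^p)\big)^m$.

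**Lemma 8.** *Assume (D) and (P), and let $\gamma>0$. There are admissible pairs $(s_i,\rho_i)$, $i\ge1$, such that, with $M_i=M(s_i,\rho_i)$,*
$$s_{i+1}<\sigma s_i,\qquad L\rho_{i+1}\le\rho_i,\qquad M_i\le\gamma,\qquad\sum_iM_i=\infty .$$

*Proof.* Suppose first that $p>2$, or that $p<2$ and $\limsup b_j>0$. The positive number $M(s,as^{1/p})$ does not depend on $s$. It is at most $\gamma$ for small $a$ if $p>2$, and for large $a$ if $p<2$. In both cases we can choose such an $a$ with $2d(-s)\le as^{1/p}$ along a sequence $s\to0$. A sparse subsequence of the pairs $(s,as^{1/p})$ has the required properties.

It remains to treat $p<2$ with $b_j\to0$. For large $j$, choose $-\tau_j\in I_j$ with $d(-\tau_j)\le2d_j$. Put $\varrho_j=4d_j$ and $\mu_j=M(\tau_j,\varrho_j)$. Then $\mu_j$ is comparable to $b_j^m$, so $\mu_j\to0$ and $\sum\mu_j=\infty$.

Discard the indices with $\varrho_j>r_*$. They satisfy $\mu_j\le C2^{-jm}$, so the remaining sum still diverges. After discarding finitely many more, all pairs $(\tau_j,\varrho_j)$ are admissible and have $\mu_j\le\gamma$. Fix $N$ with $2^{1-N}<\sigma$, and keep one residue class modulo $N$ on which the sum diverges.

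Let $j_1$ be the first remaining index. Let $j_{i+1}$ be the first remaining $j>j_i$ with $L\varrho_j\le\varrho_{j_i}$. Each index skipped at this step satisfies
$$\mu_j\le L^{pm}(\tau_j/\tau_{j_i})^m\mu_{j_i}.$$
These indices therefore contribute at most $C\mu_{j_i}$ in total. So the selection never stops, and $\sum_i\mu_{j_i}=\infty$. ∎

**Proof of sufficiency in Theorem 2.** Fix $R>0$ and $h>\gamma>0$. Take the pairs from Lemma 8, dropping initial terms so that $L\rho_1\le R$ and $s_1<R^p$. Put $l_i=\eta(M_1+\dots+M_i)$ and $l_0=0$. Let $N$ be the first index with $l_N\ge h-\gamma$, and take $r^p\le s_N$.

Let $U$ be a competitor for $P_h(R,r)$. We claim that
$$U\ge l_i\quad\text{on }B_{\rho_i}\times[-\sigma s_i,0],\qquad1\le i\le N .$$
Indeed, $U-l_{i-1}\ge0$ on $B_{L\rho_i}\times(t',0]$ for some $t'<-s_i$. This is clear for $i=1$ and follows from the induction hypothesis for $i>1$. At time $-s_i$, on the set $E_{-s_i}\cap B_{\rho_i}$, we have
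$$U-l_{i-1}\ge h-l_{i-1}>\gamma\ge M_i .$$
So (F3) proves the claim.

Hence $P_h(R,r)\ge h-\gamma$. The same argument applies to $A^*$, and Lemma 7 gives regularity. ∎

**Proof of Theorem 1.** Here $d=\zeta$ on $(-1,0)$, and (D) holds with $\kappa=1-2^{-n}$. For $p>2$, (P) is the stated condition.

Let $p<2$ and $j\ge1$. We have $\zeta_*\le d_j$ on $I_{j+1}$, and $\zeta_*\ge\min_{1\le i\le j}d_i$ on $I_j$. Therefore
$$c\sum_jb_j^m\le\int_{-1/2}^0\Big(\frac{|t|}{\zeta_*^p}\Big)^m\frac{dt}{|t|}\le C\sum_j2^{-jm}\sum_{i\le j}d_i^{-pm}\le C\sum_ib_i^m .$$
Each $b_j$ is finite, so the integral diverges exactly when (P) holds. ∎

## 5. Shrinking domains

In this section the equation is (1), $1<p<2$, and $A(\xi)=|\xi|^{p-2}\xi$. Constants $C$ may depend on $n,p,h$.

**Lemma 9.** *Let $v$ and $U$ be nonnegative supersolutions in $Q_\rho$, with $v\le h$. Suppose $v$ is a solution in $G=\{v>U\}$. Put $Q_\rho^-=Q_\rho\cap\{t<0\}$. Then*
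$$v(0,0)-U(0,0)\le C\Big(\frac{|G\cap Q_\rho^-|}{|Q_\rho^-|}\Big)^{\vartheta},\qquad\vartheta=\frac p{(p+2)(n+2)} .$$

*Proof.* We may assume $\rho=1$. For $k>0$ let $z=(v-U-k)_+\le h$. On $\{z>0\}$ put
$$X=|\nabla v|,\quad Y=|\nabla z|,\quad J=A(\nabla v)-A(\nabla U),\quad D=(X+Y)^{p-2}Y^2 .$$
The standard inequalities for $A$ give $J\cdot\nabla z\ge cD$ and $|J|\le C(X+Y)^{p-2}Y$. As $p<2$, it follows that
$$|J|\le CD^{1-1/p},\qquad|J|X\le CX^{p-1}Y .$$
Considering the cases $Y\le X$ and $Y>X$ separately, we also get
$$zX^{p-1}Y\le\varepsilon z^2X^p+C_\varepsilon D,\qquad z^2Y^p\le z^2X^p+CD. \tag{6}$$

Let $\phi\in C_0^\infty(Q_1)$ with $0\le\phi\le1$. All integrals below are over $\{z>0,\ t<0\}$. Put
$$\Gamma=\big(\|\nabla\phi\|_\infty^p+\|\phi_t\|_\infty\big)\,\big|\{z\phi>0,\ t<0\}\big| .$$
The two tests that follow are justified by Steklov averaging. The averages converge locally uniformly and $k>0$, so the averaged test functions are supported in a fixed compact subset of $G$.

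First test the inequality $(v-U)_t\le\operatorname{div}J$ with $z\phi^p$. Young's inequality gives
$$\sup_{t<0}\int z^2\phi^p+\iint D\phi^p\le C\Gamma. \tag{7}$$

Next test the same inequality with $v^2z\phi^p$, test the equation for $v$ with $vz^2\phi^p$, and add. The time derivatives combine to $\frac12\phi^p\,\partial_t(v^2z^2)$. Drop the nonnegative term at $t=0$ and the nonnegative term $v^2\phi^pJ\cdot\nabla z$. This leaves
$$\iint z^2X^p\phi^p\le C\iint\Big[zX^{p-1}Y\phi^p+\big(z^2X^{p-1}+z|J|\big)\phi^{p-1}|\nabla\phi|+z^2|\phi_t|\Big].$$
By (6), (7) and Young's inequality, $\iint z^2X^p\phi^p\le C\Gamma$. By (6) and (7) again, $\iint z^2Y^p\phi^p\le C\Gamma$.

Thus $w=z^{1+2/p}\phi$ satisfies $\sup_{t<0}\int w^2+\iint|\nabla w|^p\le C\Gamma$. By (F4),
$$\iint w^{p(n+2)/n}\le C\Gamma^{1+p/n}.$$
Use this with levels $k_i=k(1-2^{-i-1})$ and cutoffs between the cylinders of radii $\varrho_i=\frac12+2^{-i-1}$. The measures $a_i=|\{v-U>k_i\}\cap Q_{\varrho_i}^-|$ then satisfy
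$$a_{i+1}\le Cb^i\,k^{-(p+2)(n+2)/n}\,a_i^{1+p/n}.$$
By (F4), $a_i\to0$ if $|G\cap Q_1^-|\le ck^{1/\vartheta}$. In that case $v-U\le k$ in $Q_{1/2}^-$, and hence at the origin by continuity. ∎

The next lemma uses the Krylov–Safonov covering argument.

**Lemma 10.** *There are $C_1,L_1,\beta>0$, depending only on $n,p$, with the following property. Let $w\ge0$ be a supersolution in $B_{L_1}\times(t',t_1]$, nondecreasing in $t$. Let $0<\lambda<1/2$ and $t'<t_0\le t_1-C_1\lambda^{2-p}$. If*
$$|\{w(\cdot,t_0)\ge\lambda\}\cap B_1|\ge\lambda|B_1|,$$
*then $w(\cdot,t_1)\ge\lambda^\beta$ in $B_1$.*

*Proof.* Choose $\kappa=\kappa(n)$ so that a set of density greater than $2^{-n-1}$ in a cube has density at least $\kappa$ in the circumscribed ball. Take the constants of (F3), and let $L_1=(L+1)\sqrt n$ and $\mathcal Q=[-1,1]^n$. Define
$$\lambda_i=\eta^i\lambda,\quad\tau_0=t_0,\quad\tau_{i+1}=\tau_i+\theta n^{p/2}\lambda_i^{2-p},\quad F_i=\{x\in\mathcal Q:w(x,\tau_i)\ge\lambda_i\}.$$
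All $\tau_i$ are at most $t_1$ if $C_1=\theta n^{p/2}/(1-\eta^{2-p})$.

By (F3) and monotonicity in time, $F_{i+1}$ contains every dyadic subcube of $\mathcal Q$ in which $F_i$ has density greater than $2^{-n-1}$. If $\mathcal Q$ itself is such a cube, then $F_{i+1}=\mathcal Q$. Otherwise the maximal such cubes cover almost all of $F_i$, and $F_i$ has density at most $1/2$ in each. In that case $|F_{i+1}|\ge2|F_i|$.

Hence $F_i=\mathcal Q$ for some $i\le C(n)+\log_2(1/\lambda)$. For this $i$ we have $\lambda_i\ge\lambda^\beta$ with a suitable $\beta$. ∎

**Lemma 11.** *Let $\Theta$ be shrinking. There is $a=a(n,p)>0$ such that*
$$P_h(R',r')\le P_h(R',r)+P_h(R,r')+C\big(\log(R/r)\big)^{-a}$$
*whenever $0<r'\le r<R\le R'$, $R'$ is small and $R/r\ge C$.*

*Proof.* Put $\lambda=(\log(R/r))^{-1/(\beta+1)}$ and $N=\lfloor h\lambda^{-\beta}\rfloor+1$. For large $R/r$ we have $\lambda<\min\{1/2,1/L_1\}$ and $r\le\lambda^{2N}R$.

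Let $U_1$ and $U_2$ be competitors for $P_h(R',r)$ and $P_h(R,r')$. Let $v=u_\delta$ be given by Lemma 6 for $K=K(R',r')$. By compactness we can take $\delta\le\lambda$ so small that
$$U_1+\lambda>h\ \text{ on }K_\delta\cap\{t\le-r^p\},\qquad U_2+\lambda>h\ \text{ on }K_\delta\cap\overline Q_R. \tag{8}$$
By (F1), $v\le U_1+\lambda$ for $t\le-r^p$.

*Step 1: choice of a scale.* Since $v$ is nondecreasing in time for $t\le-r^p$, the function
$$\ell(\varrho)=\inf_{B_\varrho}v(\cdot,-\varrho^p)\in[0,h]$$
is nonincreasing on $[r,R]$. So one of the radii $\rho=\lambda^{2i+1}R$, $0\le i<N$, satisfies
$$\ell(\lambda\rho)-\ell(\rho/\lambda)\le h/N<\lambda^\beta. \tag{9}$$
Put $l=\ell(\rho/\lambda)$. Then $r\le\lambda\rho$, and $v\ge l$ on $B_{\rho/\lambda}\times[-(\rho/\lambda)^p,-r^p]$.

*Step 2: a bound for $l$.* The subsolution $l-\lambda-U_1\le h$ is nonpositive on $\overline B_\rho\times\{-r^p\}$. Lemma 5 and continuity give
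$$l\le U_1(0,0)+\lambda+C_0\lambda^{pm}. \tag{10}$$

*Step 3: a bound for $v(0,0)$.* Apply Lemma 10 to $v-l$, rescaled by $\rho$, with final time $-(\lambda\rho)^p$. Its conclusion would contradict (9). Therefore
$$|\{v(\cdot,t)\ge l+\lambda\}\cap B_\rho|<\lambda|B_\rho|\qquad\text{for }-\rho^p<t\le-(\lambda^p+C_1\lambda^{2-p})\rho^p .$$
So $\{v>l+\lambda\}$ has density at most $C\lambda^{2-p}$ in $Q_\rho^-$.

By (8), $v$ is a solution in $Q_\rho\cap\{v>U_2+l+\lambda\}$. Lemma 9 now gives
$$v(0,0)\le U_2(0,0)+l+\lambda+C\lambda^{(2-p)\vartheta}.$$
Combine this with (10) and with $P_h(R',r')\le v(0,0)+\lambda$. Then take infima over $U_1$ and $U_2$. ∎

**Proof of necessity in Theorem 3.** Suppose the series converges for some $h$. For large $k$ and $N\ge k+3$, Lemma 11 gives
$$P_h(R_k,R_N)\le P_h(R_k,R_{k+2})+P_h(R_{k+1},R_N)+C2^{-ak}.$$
Iterating,
$$P_h(R_k,R_N)\le\sum_{j\ge k}\big(P_h(R_j,R_{j+2})+C2^{-aj}\big).$$
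So we can fix $R=R_k$ with $P_h(R,R_N)\le h/4$ for all $N\ge k+3$.

Suppose the origin is regular. By [BBGP, Theorem 3.3] it has a strong barrier family. In particular, there is a positive $p$-superparabolic $w$ in $\Theta$ that tends to zero at the origin and satisfies $w\ge h$ on $\Theta\setminus Q_{R/2}$. Choose $\rho<R$ with $w\le h/4$ on $\Theta\cap\overline Q_\rho$.

Let $2r^p<\rho^p$, and let $U$ be a competitor for $P_h(R,r)$. By (F1),
$$U\ge h-w\quad\text{in }\Theta\cap Q_R\cap\{t<-r^p\}.$$
Also $U\ge h$ on $K(R,r)$. Hence $U\ge3h/4$ on $\overline B_\rho\times\{-2r^p\}$. Lemma 5, applied to $3h/4-U$, gives
$$P_h(R,r)\ge3h/4-C_0(2r^p/\rho^p)^m .$$
For $r=R_N$ with $N$ large, this is a contradiction. ∎

**Proof of sufficiency in Theorem 3.** Let $\Theta$ be arbitrary. Fix $R>0$ and $h>\gamma>0$. Let $u_k$ be the potential of $K(R_k,R_{k+2})$ at height $\gamma$. It is a solution in $Q_{R_{k+2}}$, and $R_{k+3}=R_{k+2}^2$. By the rescaled Hölder estimate,
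$$e_k:=\inf_{Q_{2R_{k+3}}}u_k\ge P_\gamma(R_k,R_{k+2})-CR_{k+2}^\alpha$$
for some $\alpha>0$. So $\sum e_k=\infty$ along some residue class modulo $3$.

Let $U$ be a competitor for $P_h(R,r)$, and suppose $r\le R_{k+2}<R_k\le R$. If $U\ge l$ on $Q_{2R_k}$ with $l\le h-\gamma$, then $U-l$ is a competitor for $P_\gamma(R_k,R_{k+2})$. Therefore $U\ge l+e_k$ on $Q_{2R_{k+3}}$.

Start with $l=0$ and repeat along the residue class. After finitely many steps, whose number is independent of $U$ and $r$, the level exceeds $h-\gamma$. Hence $P_h(R,r)\ge h-\gamma$ for small $r$, and Lemma 7 gives regularity. ∎

## 6. Proof of Theorem 4

Let $p>2$, $\lambda=n(p-2)+p$ and $T(t)=1+\lambda\big(\frac p{p-2}\big)^{p-1}t$. We use the Barenblatt solution
$$Z(x,t)=T^{-n/\lambda}\Big(1-\big(|x|T^{-1/\lambda}\big)^{p/(p-1)}\Big)_+^{(p-1)/(p-2)},\qquad t\ge0 .$$
Its rescalings $Z_{h,\rho}(x,t)=hZ(x/\rho,h^{p-2}t/\rho^p)$ also solve (1). Let $c\in(0,1)$ be the minimum of $Z$ on $\overline B_{1/2}\times[0,1]$, and let $L_2=T(1)^{1/\lambda}$. For $j\ge1$ put
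$$h_j=(1-c/2)^j,\qquad\rho_j=\delta^j,\qquad s_j=h_j^{2-p}\rho_j^p .$$
Here $\delta>0$ is so small that $L_2\delta<1/2$ and $s_{j+1}/s_j=s_1\le1/4$. Define
$$\Theta=\big(B_1\times(-1,0)\big)\setminus\bigcup_jK_j,\qquad K_j=\overline B_{\rho_j}\times\{-s_j\}.$$

*A traditional barrier.* Put $w_j=2h_j$ for $t\le-s_j$, and $w_j=2h_j-Z_{h_j,\rho_j}(x,t+s_j)$ for $t>-s_j$. This is a solution off $K_j$, and $w_j\ge h_j$. In $\Theta$ we have

* $w_j=2h_j$ outside $S_j=\overline B_{L_2\rho_j}\times[-s_j,0)$;
* $w_j\le(2-c)h_j=2h_{j+1}$ in $G_j=B_{\rho_j/2}\times(-s_j,0)$.

Note that $G_{j+1}\subset S_{j+1}\subset G_j$.

Let $W_1=w_1$. Let $W_{j+1}=\min\{W_j,w_{j+1}\}$ in $\Theta\cap G_j$, and $W_{j+1}=W_j$ elsewhere. In $(\Theta\cap G_j)\setminus S_{j+1}$ we have $W_j\le w_j\le w_{j+1}$. So $W_{j+1}=W_j$ outside $S_{j+1}$, and each $W_j$ is continuous. By the pasting lemma [BBGP, Lemma 2.9], each $W_j$ is $p$-superparabolic.

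The limit $W$ equals $W_j$ outside $S_{j+1}$, so it is also $p$-superparabolic in $\Theta$. It satisfies $W\ge h_j$ outside $S_{j+1}$, and $W\le2h_{j+1}$ in $\Theta\cap G_j$. Since the sets $S_j$ shrink to the origin and $h_j\to0$, $W$ is a traditional barrier.

*Irregularity.* Put $t_j=-s_j-c^{p-2}\rho_j^p\in[-2s_j,-s_j)$ and $V_j(x,t)=Z_{1/c,\,2\rho_j}(x,t-t_j)$. Then $V_j\ge1$ on $K_j$. For $t\ge-s_j/2$,
$$V_j\le\varepsilon_j:=C(\rho_j^p/s_j)^{n/\lambda}=Ch_j^{n(p-2)/\lambda}.$$
Choose $J$ with $\sum_{j\ge J}\varepsilon_j\le1/2$. Let $f=(1-|x|)(1+t/s_J)_+$ and $v\in\mathcal L_f$. By (F1), $v\le1$ and $v(\cdot,t_J)\le0$.

Suppose $v(\cdot,t_j)\le l$ with $l\ge0$. By (F1) in $\Theta\cap\{t_j<t<-s_{j+1}\}$, we have $v\le l+V_j$ there. Since $-s_j/2\le t_{j+1}<-s_{j+1}$, it follows that $v(\cdot,t_{j+1})\le l+\varepsilon_j$.

Hence $\underline Hf(0,t_j)\le1/2<f(0,0)$ for all $j\ge J$, and the origin is irregular. ∎

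## 7. An example in the subcritical range

**Proposition 12.** *Let $1<p<2n/(n+1)$. Put*
$$\rho_j=1/j!,\qquad r_j=j^{-1/(2n)}\rho_j,\qquad s_j=j^{p-2}\rho_j^p,\qquad F_j=\overline B_{r_j}(x_j),$$
*where $|x_j|=\rho_j/2$. For large $J$, the origin is irregular for (1) in*
$$\Theta=\big(B_1\times(-1,0)\big)\setminus\bigcup_{j\ge J}\big(F_j\times\{-s_j\}\big).$$

*Proof.* Let $\nu=(n-p)/(p-1)$. The assumption on $p$ is equivalent to $\nu>pm$. Take $J\ge16$ so large that $r_j<\rho_j/12$ and $s_{j+1}\le s_j/4$ for $j\ge J$. Put $\varrho_j=j\rho_j/4$, so that $\varrho_{j+1}=\rho_j/4$.

Let $f=(1+t/s_J)_+$ and $v\in\mathcal L_f$. Then $v\le1$ and $v(\cdot,-2s_J)\le0$.

Suppose $v\le l$ on $\overline B_{\varrho_j}\times\{-2s_j\}$, with $l\ge0$. For $-2s_j\le t<-s_{j+1}$, the only removed ball is $F_j$. Apply Lemma 5 on this time interval, to balls of radius $\varrho_j/4$ and $r_j$ respectively. This gives
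$$v\le l+Cj^{-1-pm}\ \text{ on }|x|=\varrho_j/2,\qquad v\le l+Cj^{-1}(\rho_j/r_j)^{pm}\ \text{ on }|x-x_j|=3r_j .$$
Between these spheres, compare $v$ with the stationary solution
$$l+Cj^{-1-pm}+Cj^{-1}(\rho_j/r_j)^{pm}\big(3r_j/|x-x_j|\big)^\nu .$$
On $\overline B_{\varrho_{j+1}}\times\{-2s_{j+1}\}$ we have $|x-x_j|\ge\rho_j/4$, and so
$$v\le l+Cj^{-1-pm}+Cj^{-1-(\nu-pm)/(2n)}.$$
The increments are summable, and $C$ does not depend on $J$. For large $J$ we conclude that $\underline Hf(0,-2s_j)\le1/2<f(0,0)$ for all $j\ge J$. ∎

Since $(s_j/\rho_j^p)^m=1/j$, this domain satisfies (P). So (D) cannot be dropped from Theorem 2.

The example also shows that the capacity criterion of [AP1] fails in this range. That series has one term for each dyadic time $s$. The term is the supremum of those $q\le h$ for which $E\cap(\overline B_r\times[-4s,-2s])$, where $q^{2-p}r^p=s$, has capacity at height $h$ exceeding $C_*qr^n$. A ball $F$ in a time slice has capacity $h|F|$, the mass of the initial datum $h\mathbf 1_F$.

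Take a dyadic $s\in[s_j/4,s_j/2]$ and $r=\rho_j$. Then $q$ is comparable to $1/j$, while $|F_j|/(qr^n)\to\infty$. So the series diverges at every height, although the origin is irregular.

## References

[AP1] B. Avelin and M. Parviainen, *Wiener's criterion and resolutivity for the p-parabolic equation*, arXiv:2610.26466 (2026).

[AP2] B. Avelin and M. Parviainen, *Regularity of soda-can domains for the p-parabolic equation*, arXiv:2610.06497 (2026).

[BBG] A. Björn, J. Björn and U. Gianazza, *The Petrovskiĭ criterion and barriers for degenerate and singular p-parabolic equations*, Math. Ann. 368 (2017), 885–904.

[BBGP] A. Björn, J. Björn, U. Gianazza and M. Parviainen, *Boundary regularity for degenerate and singular parabolic equations*, Calc. Var. Partial Differential Equations 52 (2015), 797–827.

[D] E. DiBenedetto, *Degenerate Parabolic Equations*, Springer, 1993.

[DGV] E. DiBenedetto, U. Gianazza and V. Vespri, *Harnack's Inequality for Degenerate and Singular Parabolic Equations*, Springer, 2012.

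[DH] E. DiBenedetto and M. A. Herrero, *Non-negative solutions of the evolution p-Laplacian equation. Initial traces and Cauchy problem when 1<p<2*, Arch. Rational Mech. Anal. 111 (1990), 225–290.

[L] J.-L. Lions, *Quelques méthodes de résolution des problèmes aux limites non linéaires*, Dunod, 1969.

[Lq] P. Lindqvist, *A criterion of Petrowsky's kind for a degenerate quasilinear parabolic equation*, Rev. Mat. Iberoam. 11 (1995), 569–578.

[P] I. Petrovskiĭ, *Zur ersten Randwertaufgabe der Wärmeleitungsgleichung*, Compos. Math. 1 (1935), 383–419.
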